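\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\Cl}{\mathsf C}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Tightness of the maximum of Ising interfaces throughout the rigid phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

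\begin{abstract}
Dobrushin boundary conditions force an interface into the Ising model on a cylinder of side length $n$ in $\Z^d$, $d\ge3$. Exponential tails for its height and tightness of its maximum have been proved by cluster expansions, at very low temperature. We show that both hold at every temperature at which the Dobrushin state is not translation invariant. Taking the interface to be the boundary of the random-cluster component of the plus boundary, its maximum $M_n$ then has mean of order $\log n$, and $M_n-\E M_n$ has exponential tails uniformly in $n$. By known rigidity results, this covers every $\beta>\beta_c(d)$ when $d\ge4$, and every $\beta>\beta_c(2)$ when $d=3$. The proof uses no small parameter. It leaves the highest point of the interface in place and raises the boundary conditions beneath it.
\end{abstract}
\maketitle

\section{Introduction}

Fix $d\ge3$ and let $\hgt(v)$ be the last coordinate of $v\in\Z^d$. We consider the Ising model on the cylinder
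\[\Lambda_n=\{-n,\dots,n\}^{d-1}\times\Z ,\]
in which $\sigma$ has weight $\exp[-\beta\sum_{u\sim v}\one\{\sigma_u\ne\sigma_v\}]$. We impose \emph{Dobrushin boundary conditions}: the spins outside $\Lambda_n$ are plus at heights $\le0$ and minus at heights $\ge1$. The resulting measures $\mu_n^\mp$ converge to a Gibbs state $\mu^\mp$ that is invariant under horizontal translations~\cite{MMS}. Call $\beta$ \emph{rigid} if $\mu^\mp$ is not invariant under vertical translations. A rigid $\beta$ exceeds the critical point $\beta_c(d)$, so the spontaneous magnetization $\theta$ is positive.

Dobrushin~\cite{Dob} proved that all large $\beta$ are rigid, and van Beijeren~\cite{vB} extended this to all $\beta>\beta_c(d-1)$. Recently, Jiang and Lang~\cite{JL} proved that for $d\ge4$ every $\beta>\beta_c(d)$ is rigid. For $d=3$, rigidity is expected to end at a roughening transition strictly inside the ordered phase, which remains an open problem.

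The quantitative theory of the interface covers much less of the phase diagram. For large $\beta$, Dobrushin showed that its height above a point has exponential tails. Gheissari and Lubetzky proved a law of large numbers for its maximum~\cite{GL1}, and then tightness and Gumbel tails for the centered maximum~\cite{GL2}. Chen and Lubetzky~\cite{CL} obtained the corresponding results for Potts and random-cluster interfaces, building on Gielis and Grimmett~\cite{GG}. All these proofs rest on a cluster expansion and on maps between interfaces whose energy gain must beat their entropy, so they need $\beta$ large. The theorems of~\cite{vB,JL} quoted above assert symmetry breaking, and do not by themselves give a tail bound. For planar height functions, Lammers~\cite{Lam} showed that localization always comes with exponential decay, but his argument uses planar topology, which is lost for a surface with overhangs.

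We show that rigidity alone suffices. At general $\beta$ one must first say what the interface is. Minority spins can percolate inside a pure phase~\cite{ABL}, so the component of disagreeing faces used in~\cite{Dob,GL1,GL2} is no longer suitable. We use the random-cluster interface, as in~\cite{GG,CL}. Given $\sigma\sim\mu_n^\mp$, declare each edge with equal endpoint spins open with probability $p=1-e^{-\beta}$, independently. Let $\cC$ be the set of sites of $\Lambda_n$ joined by an open path to the plus boundary. The interface is the boundary of $\cC$, and its maximum is
\[M_n=\max\big(\{0\}\cup\{\hgt(v):v\in\cC\}\big).\]
Write $\P$ and $\E$ for probability and expectation in this coupling.

\begin{maintheorem}\label{thm:max}
Let $d\ge3$ and let $\beta$ be rigid. There exist $C,c>0$ such that, for all large $n$, we have $c\log n\le\E M_n\le C\log n$ and, for all $r\ge0$,
\[ce^{-Cr}\le\P(M_n\ge\E M_n+r)\le Ce^{-cr},\qquad \P(M_n\le\E M_n-r)\le Ce^{-cr}.\]
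In particular, the sequence $(M_n-\E M_n)$ is tight.
\end{maintheorem}

On the way we prove that the rigid phase is sharp: any breaking of vertical translation invariance implies Dobrushin's exponential localization.

\begin{maintheorem}\label{thm:tail}
Let $d\ge3$ and let $\beta$ be rigid. There exist $C,c>0$ such that, for all $n$ and all $v\in\Lambda_n$ with $\hgt(v)\ge1$,
\[\P(v\in\cC)\le Ce^{-c\hgt(v)}\qquad\text{and}\qquad|\mu^\mp(\sigma_v)+\theta|\le Ce^{-c\hgt(v)}.\]
\end{maintheorem}

Combining these with~\cite{JL} and~\cite{vB} gives the following.

\begin{maincor}
The conclusions of Theorems~\ref{thm:max} and~\ref{thm:tail} hold for every $\beta>\beta_c(d)$ if $d\ge4$, and for every $\beta>\beta_c(2)$ if $d=3$.
\end{maincor}

\begin{remark}
The results say nothing about rough interfaces, namely the conjectured rough phase in $d=3$ and the tilted interfaces of~\cite{LL}. For large $\beta$, the works~\cite{GL2,CL} also give a doubly exponential left tail and identify the centering. We do not extend those two refinements.
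\end{remark}

\subsection{Proof strategy and outline}
Let $\P_J$ be the measure in which the sign of the boundary condition changes at height $J$ instead of $0$, so that $\P_J(M_n=h)=\P(M_n=h-J)$. The main step is to prove, for a constant $J$ and all $h$ beyond a fixed quantile of $M_n$, that
\begin{equation}\label{eq:goal}
\P(M_n=h)\le\tfrac12\,\P_J(M_n=h).
\end{equation}
The event that a site $x$ is the highest point of $\cC$ is not monotone, since $\cC$ must reach $x$ and avoid everything above $x$. An inequality of van den Berg, H\"aggstr\"om and Kahn~\cite{BHK} allows us to condition on the avoidance. Under that conditioning, raising the boundary still helps $\cC$ to reach $x$. We have to show that it helps by a definite factor.

\subsubsection{Submerging the base of the peak}
A path from $x$ to the plus boundary passes some site $v$ at a given height $k$. Under $\P$ this should cost $e^{-ck}$, whereas under $\P_{20k}$ the site $v$ lies deep in the plus phase and it costs nothing. Proposition~\ref{prop:raise} makes this precise. There are two cases, according to the volume of $\cC$ near $v$. If the volume is large, then the minus phase has a density deficit, which we control by a sub-multiplicative inequality. If it is small, we cut $\cC$ along a small section and are left with an unlikely finite cluster. The choice of the section adapts the minimal section argument from the $L^1$ theory of the Wulff construction (see~\cite{BIV}). The same two cases prove Theorem~\ref{thm:tail}.

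\subsubsection{Locating the base}
The site $v$ is not known in advance. The peak has height of order $\log n$ and may wander, so a union bound over $v$ would lose a power of $\log n$. Instead, we reveal $\cC$ in windows at heights $10^ik$, each window being centered on what was found in the one above. This locates $v$ among $e^{o(k)}$ sites. The revealed information only says that some sites are reached and others avoided, and the avoided sites are few for their height. Proposition~\ref{prop:raise} therefore still applies.

\subsection{Organization}
Section~\ref{sec:pre} collects the correlation inequalities and the coarse graining. Section~\ref{sec:dens} proves the density estimate, starting from rigidity. Section~\ref{sec:dec} treats the two cases above and proves Theorem~\ref{thm:tail}. Section~\ref{sec:raise} raises the boundary in the presence of a peak, and Section~\ref{sec:tight} proves \eqref{eq:goal} and Theorem~\ref{thm:max}.

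\section{Preliminaries}\label{sec:pre}

From now on $\beta$ is rigid. Distances are in $\ell^\infty$. Constants may depend on $d$ and $\beta$, but never on $n$. A \emph{column} is an element of the base $\{-n,\dots,n\}^{d-1}$, and a \emph{$\rho$-square} is a cube of $\rho^{d-1}$ columns contained in the base. For a set $Q$ of columns, let $Q(a,a']=Q\times\{a+1,\dots,a'\}$. Inequalities on $\Lambda_n$ that we quote for finite graphs follow by truncating the cylinder and passing to the limit.

\subsection{The random-cluster representation}
Let $\phi$ be the random-cluster measure with parameters $p$ and $q=2$ on the edges having an endpoint in $\Lambda_n$, wired on the outer vertex boundary $\partial\Lambda_n$; see~\cite{Gri}. The wiring affects only the weights: $A\con A'$ always means that there is an open path from $A$ to $A'$. Let $\Cl(A)$ be the set of sites of $\Lambda_n$ connected to $A$, including those of $A$. For $b\in\Z$, set
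\[S_b=\{v\in\partial\Lambda_n:\hgt(v)\le b\},\qquad T_b=\partial\Lambda_n\setminus S_b,\qquad\P_b=\phi(\,\cdot\mid S_b\ncon T_b).\]
Under $\P_b$ we write $S,T$ for $S_b,T_b$, and put $\cC=\Cl(S)$ and $M_n=\max(\{b\}\cup\hgt(\cC))$. The open edges under $\P$ have law $\P_0$. Given them, $\sigma$ is plus on $\Cl(S)$, minus on $\Cl(T)$, and has independent uniform signs on the other clusters. By the FKG inequality, $\phi$ dominates $\P_b$.

\begin{lemma}\label{lem:bhk}
Let $b\le b'$. Let $D\subset\Lambda_n$ be finite, and let $Z\subset\Lambda_n\setminus D$ lie at heights $>b'$. Write $\P_b^{D,Z}=\phi(\,\cdot\mid S_b\cup D\ncon T_b\cup Z)$.
\begin{enumerate}[(a)]
\item Under $\P_b^{D,Z}$, bounded functions that increase with the open cluster of $S\cup D$ and decrease with the open cluster of $T\cup Z$ (both viewed as edge sets) are positively correlated.
\item If $X\subset D$, and $F(U,V)$ is bounded, increasing in $U$ and decreasing in $V$, then
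\[\E_b^{D,Z}F\big(\Cl(S_b\cup X),\Cl(T_b\cup Z)\big)\le\E_{b'}^{D,Z}F\big(\Cl(S_{b'}\cup X),\Cl(T_{b'}\cup Z)\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The theorem of~\cite[\S2]{BHK} states that the property in (a) holds for a random-cluster measure with $q\ge1$ on any finite graph, conditioned on the disconnection of any two vertex sets. Contracting each of $S_b$ and $T_b$ to a vertex changes the weights on the conditioning event by a constant factor. This gives (a).

For (b), contract $S_b$, $S_{b'}\setminus S_b$ and $T_{b'}$ to three vertices $\mathsf s,\mathsf m,\mathsf t$. Let $\nu$ be the random-cluster measure on this graph, conditioned on $\{\mathsf s\}\cup D\ncon\{\mathsf t\}\cup Z$. Counting clusters shows that $\P_b^{D,Z}$ and $\P_{b'}^{D,Z}$ have $\nu$-densities proportional to
\[\one\{\mathsf m\ncon\{\mathsf s\}\cup D\}\,2^{-\one\{\mathsf m\ncon\mathsf t\}}\qquad\text{and}\qquad\one\{\mathsf m\ncon\{\mathsf t\}\cup Z\}\,2^{-\one\{\mathsf m\ncon\mathsf s\}},\]
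respectively. In the order of (a), the first is decreasing and the second is increasing. Let $\tilde F=F(\Cl(\{\mathsf s\}\cup X),\Cl(\{\mathsf t\}\cup Z))$, with clusters taken in the contracted graph. It is increasing, so $\E_b^{D,Z}\tilde F\le\nu(\tilde F)\le\E_{b'}^{D,Z}\tilde F$ by~\cite{BHK}. Finally, the integrand on the left of (b) is at most $\tilde F$ under $\P_b^{D,Z}$, and the integrand on the right is at least $\tilde F$ under $\P_{b'}^{D,Z}$.
\end{proof}

We will also use a simple modification of configurations.

\begin{lemma}\label{lem:grow}
Fix $v\in\Lambda_n$ and $J\ge1$. Suppose that $v\in\cC$ and that none of $v+e_d,\dots,v+Je_d$ is in $\cC$. Open the vertical segment from $v$ to $v+Je_d$, and close all other edges touching these $J$ sites. This adds exactly these sites to $\cC$. There is a constant $C_0$ such that any set of such configurations has $\P$-probability at most $e^{C_0J}$ times that of its image.
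\end{lemma}

\begin{proof}
The edges between $\cC$ and the $J$ sites were already closed, so $\cC$ changes as stated and $S\ncon T$ still holds. At most $2dJ$ edges change, and the bound follows from finite energy.
\end{proof}

\subsection{The reflection inequality}
Let $\bar v$ be the mirror image of $v$ in the plane at height $\frac12$. For $\hgt(v)\ge1$, put $t_v=\frac12(\sigma_{\bar v}-\sigma_v)$ and $s_v=\frac12(\sigma_{\bar v}+\sigma_v)$. If $\Lambda'\subset\Lambda$ are cylinders with finite bases and $A$ is a finite subset of the upper half of $\Lambda'$, then
\begin{equation}\label{eq:leb}
\mu_\Lambda^\mp\Big(\prod_{v\in A}t_v\Big)\le\mu_{\Lambda'}^\mp\Big(\prod_{v\in A}t_v\Big).
\end{equation}
This is a Lebowitz inequality~\cite{Leb}, of the kind used for interfaces in~\cite{vB,MMS}. We recall why it holds. The interaction is ferromagnetic in $t$ and in $s$, apart from even single-site terms, and the boundary acts as a nonnegative field on $t$. For two independent copies, all single-site moments of $t+t'$, $t-t'$, $s'+s$, $s'-s$ are nonnegative. Indeed, they vanish unless the four exponents have equal parity, and the product of the four variables is $(t^2-t'^2)^2$. Ginibre's expansion then shows that $\prod_At_v$ is positively correlated with each $t_u$. Sending the field on $t$ to infinity on $\Lambda\setminus\Lambda'$ gives \eqref{eq:leb}.

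For $z\ge1$, let $a(z)=\mu^\mp(t_v)$, where $\hgt(v)=z$. By \eqref{eq:leb}, the value $a_r(z)$ of $\mu_r^\mp(t_v)$ on the axis decreases to $a(z)$ as $r\to\infty$. Moreover, for $v\in\Lambda_n$ at height $z$,
\begin{equation}\label{eq:lower}
\P(\bar v\con S)-\P(\bar v\con T)=\mu_n^\mp(\sigma_{\bar v})=\mu_n^\mp(t_v)\ge a(z).
\end{equation}
If the columns of $v$ and $w$ are at distance more than $2r+2$ from each other and from $\partial\Lambda_n$, then \eqref{eq:leb}, applied with $\Lambda'$ a union of two cylinders, gives
\begin{equation}\label{eq:two}
\mu_n^\mp(t_vt_w)\le a_r(\hgt(v))\,a_r(\hgt(w)).
\end{equation}

\subsection{The pure phases}
For an integer $K$ and $u\in\Z^d$, consider the \emph{block} $B_u=Ku+\{0,\dots,K-1\}^d$. Let $B_u^+$ and $B_u^{++}$ be the unions of the blocks $B_{u'}$ with $|u'-u|\le1$ and $|u'-u|\le3$, respectively. Call $u$ \emph{good} if the open edges inside $B_u^+$ form exactly one cluster of diameter at least $K$, and this cluster meets every block of $B_u^+$. Otherwise call $u$ \emph{bad}.

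\begin{theorem}\label{thm:input}
Let $d\ge3$ and $\beta>\beta_c(d)$.
\begin{enumerate}[(a)]
\item \textup{(Pisztora~\cite{Pis}, Bodineau~\cite{Bod1})} For every $\delta>0$ there is $K$ such that $u$ is bad with probability at most $\delta$ under the random-cluster measure on $B_u^{++}$, for any boundary condition.
\item \textup{(Bodineau~\cite{Bod2})} Every translation-invariant Gibbs state is a mixture of the pure phases $\mu^+$ and $\mu^-$.
\item \textup{(Duminil-Copin, Goswami and Raoufi~\cite{DGR})} The free and wired random-cluster measures on a ball of radius $2r$, restricted to the ball of radius $r$, are within $Ce^{-cr}$ in total variation.
\end{enumerate}
\end{theorem}

Part (c) is needed only for the second bound in Theorem~\ref{thm:tail}.

\begin{lemma}\label{lem:upper}
For every $\eta>0$ there are $r,\rho_0,C,c>0$ with the following property. Let $B=Q(a,a']$, where $Q$ is a disjoint union of $\rho$-squares with $\rho\ge\rho_0$, and let $A\subset B$. With $\phi$-probability at least $1-Ce^{-c|B|}$, at most $\theta|A|+\eta|B|$ sites of $A$ are connected to $\partial\Lambda_n$ or to distance $r$.
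\end{lemma}

\begin{proof}
Choose $r$ so that, under the wired measure on a ball of radius $r$, the center is connected to the boundary with probability at most $\theta+\eta/3$. For large $\rho_0$, at most $\eta|B|/3$ sites of $B$ are within distance $r+1$ of $\partial\Lambda_n$. Split the other sites of $A$ into residue classes modulo $2r+1$. In each class, the indicators of being connected to distance $r$ are dominated by independent Bernoulli$(\theta+\eta/3)$ variables. Hoeffding's inequality and a union bound over the classes finish the proof.
\end{proof}

\section{The density of the minus phase}\label{sec:dens}

This section shows that a density deficit of $\Cl(T)$ along a vertical tube is exponentially unlikely in the length of the tube. The rate can be made as large as we wish by widening the tube.

\begin{proposition}\label{prop:dens}
Let $\eta>0$ and $f\ge8/\eta$. For all sufficiently large $\rho$ and $k$, all $n$ and every $\rho$-square $Q$, setting $\lambda=f/|Q|$,
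\[\E\exp\big(-\lambda\,|\Cl(T)\cap Q(0,k]|\big)\le e^{-(\theta-\eta)fk}.\]
\end{proposition}

We first extract a statement at one scale from rigidity.

\begin{lemma}\label{lem:profile}
The sequence $a(z)$ increases to $\theta$ as $z\to\infty$.
\end{lemma}

\begin{proof}
Let $\nu_z$ be the vertical translate of $\mu^\mp$ that brings height $z$ to the origin. By monotonicity in boundary conditions, $\nu_z$ decreases stochastically in $z$. Hence $a(z)$ is nonnegative and nondecreasing. If it vanished identically, the ordered measures $\nu_z$ would have the same magnetizations and would coincide, contrary to rigidity. So $\lim a(z)>0$.

Let $H_z$ be the horizontal ergodic average of $\sigma$ at height $z$ under $\mu^\mp$. As $\mu^+$ dominates $\mu^\mp$, we have $H_z\le\theta$ almost surely. By \eqref{eq:two}, the horizontal average of $t$ at height $z$ has variance zero. Thus
\[H_z=H_{1-z}-2a(z)\le\theta-2a(z)\qquad\text{almost surely.}\]
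The limit $\nu_\infty$ of $\nu_z$ is translation invariant, so by Theorem~\ref{thm:input}(b) its horizontal average $H_\infty$ takes only the values $\pm\theta$. The variables $H_z$ stochastically dominate $H_\infty$ and their means converge to its mean, so they converge to it in law. The last display rules out the value $+\theta$. Therefore $a(z)=-\mu^\mp(H_z)\to\theta$.
\end{proof}

\begin{lemma}\label{lem:onescale}
For every $\eta>0$ there is $\ell$ such that the following holds for $A=Q(0,\ell]$ and $\bar A=Q(-\ell,0]$. As $\rho\to\infty$, uniformly in $n$ and in the $\rho$-square $Q$,
\[\P\big(|\Cl(T)\cap A|\le(\theta-\eta)|A|\big)\to0\qquad\text{and}\qquad\limsup\frac1{|A|}\sum_{v\in\bar A}\P(v\con T)\le\eta.\]
\end{lemma}

\begin{proof}
Let $\varepsilon=\eta/6$, and choose $\ell$ so that $\bar a=\frac1\ell\sum_{z=1}^\ell a(z)\ge\theta-\varepsilon$. By Lemma~\ref{lem:upper}, with probability tending to one, $|\Cl(S)\cap\bar A|\le(\theta+\varepsilon)|A|$. Taking expectations and using \eqref{eq:lower} gives the second assertion.

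By \eqref{eq:lower} and \eqref{eq:two}, the average of $t_v$ over $A$ tends to $\bar a$ in $L^2$, uniformly in $n$ and $Q$. Given the open edges, the clusters that avoid $\partial\Lambda_n$ make a symmetric contribution to $\sum_At_v$. So with conditional probability at least $\frac12$,
\[2\sum_{v\in A}t_v\le|\Cl(S)\cap\bar A|+|\Cl(T)\cap A|.\]
The right-hand side is therefore at least $2(\bar a-\varepsilon)|A|$ with probability tending to one. Together with the bound on $|\Cl(S)\cap\bar A|$, this yields $|\Cl(T)\cap A|\ge(\theta-5\varepsilon)|A|$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:dens}}}]
Let $g(k)$ be the expectation to be bounded. Let $D$ contain each site of $Q(0,k]$ independently with probability $1-e^{-\lambda}$. Averaging over $D$, we have $g(k)=\E_D\,\P(D\ncon T)$.

Take $\ell$ from Lemma~\ref{lem:onescale} with parameter $\eta'=\eta(1-p)^{2d}/8$, and let $A=Q(0,\ell]$. Split the random subset of $Q(0,k+\ell]$ into its part $D_1$ in $A$ and its part $D_2$ above $A$. By Lemma~\ref{lem:bhk}(b),
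\[\P(D_2\ncon T\mid D_1\ncon T)\le\P_\ell(D_2\ncon T\mid D_1\ncon T)\le\frac{\P_\ell(D_2\ncon T)}{\P_\ell(D_1\ncon T)}.\]
By vertical translation, the last numerator averages to $g(k)$. Hence
\[g(k+\ell)\le\kappa\,g(k),\qquad\text{where}\qquad\kappa=\E_{D_1}\frac{\P(D_1\ncon T)}{\P_\ell(D_1\ncon T)}.\]
Put $\varepsilon_v=\P_\ell(v\con T)$. Closing the edges at $v$ shows that $1-\varepsilon_v\ge(1-p)^{2d}$. By Lemma~\ref{lem:bhk}(a), $\P_\ell(D_1\ncon T)\ge\prod_{v\in D_1}(1-\varepsilon_v)$. Therefore
\[\kappa\le\E\prod_{v\in A}\Big(e^{-\lambda}+(1-e^{-\lambda})\frac{\one\{v\ncon T\}}{1-\varepsilon_v}\Big)\le g(\ell)\exp\Big(\lambda(1-p)^{-2d}\sum_{v\in A}\varepsilon_v\Big).\]
For large $\rho$, Lemma~\ref{lem:onescale} gives $g(\ell)\le2e^{-(\theta-\eta')f\ell}$ and $\sum_A\varepsilon_v\le2\eta'|A|$. Since $f\ge8/\eta$, it follows that $\kappa\le e^{-(\theta-\eta/2)f\ell}$. Now $g(k)\le\kappa^{\lfloor k/\ell\rfloor}$, which proves the claim for large $k$.
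\end{proof}

\section{Exponential tails of the interface}\label{sec:dec}

We bound the probability that $\cC$ reaches several given sites above the interface. The bound is a weighted sum of events to which Lemma~\ref{lem:bhk} applies, and it allows for conditions on $\cC$ at greater heights.

Let $v_1,\dots,v_m\in\Lambda_n$ have heights in $[k,10k]$ and pairwise distances greater than $k$. Let $R$ be the set of sites of $\Lambda_n$ with height in $(0,11k]$ whose column is within distance $k$ of the column of some $v_i$. For $Y,Z\subset\Lambda_n$ at heights $>20k$, define
\[\cG=\{Y\subset\Cl(S)\}\cap\{S\cup\{v_1,\dots,v_m\}\ncon T\cup Z\}\cap\{\text{each $v_i$ is connected to distance $k/4$}\}.\]

\begin{proposition}\label{prop:dec}
There is $c_1>0$ such that the following holds for every $m\ge1$, every $k\ge k(m)$ and all $v_1,\dots,v_m$ as above. There are weights $w(D,X)\ge0$, indexed by pairs $X\subset D\subset R$, such that
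\begin{equation}\label{eq:wsum}
\sum_{D,X}w(D,X)\,(2/\theta)^{|X|}\,\P(D\ncon T)\le e^{-c_1mk}
\end{equation}
and, for all $Y,Z$ as above,
\begin{equation}\label{eq:dec}
\P(\cG)\le\sum_{D,X}w(D,X)\,\P\big(Y\subset\Cl(S\cup X),\ S\cup D\ncon T\cup Z\big).
\end{equation}
\end{proposition}

Let $\cK=\Cl(S\cup\{v_1,\dots,v_m\})$. For $\eta>0$, call $i$ \emph{thin} if the ball of radius $k/4$ about $v_i$ contains fewer than $\eta k^d$ sites of $\cK$, and \emph{thick} otherwise. The proposition follows by adding the weights from the next two lemmas, with $F=2c_1m$.

\begin{lemma}\label{lem:thin}
There are $\eta,c_1>0$ such that, for all $m$ and all large $k$, the probability $\P(\cG,\text{ every $i$ is thin})$ has a bound of the form \eqref{eq:dec}, with weights supported on $D=X$ and satisfying $\sum w(X,X)(2/\theta)^{|X|}\le e^{-2c_1mk}$.
\end{lemma}

\begin{lemma}\label{lem:thick}
For all $\eta,F>0$, all $m$ and all $k\ge k(\eta,F,m)$, the probability $\P(\cG,\text{ some $i$ is thick})$ has a bound of the form \eqref{eq:dec}, with weights supported on $X=\emptyset$ and satisfying $\sum w(D,\emptyset)\P(D\ncon T)\le e^{-Fk}$.
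\end{lemma}

\subsection{The thin case}

\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem:thin}}}]
We choose constants in the order $\delta,K,\gamma,\eta$, where $K$ is given by Theorem~\ref{thm:input}(a) and $\gamma\le\frac12 11^{-d}$. Let $L=\lfloor k/(8K)\rfloor$. In Steps 1 and 2 we fix a configuration in the event and one index $i$, and let $B_o$ be the block containing $v_i$.

\smallskip\noindent\emph{Step 1: a small section.}
For $r\le L$, consider the indices $u$ with $|u-o|\le r$ whose blocks meet $\cK$. Call two of them adjacent if their distance is at most $10$, and let $U_r$ be the component of $o$. Let $V_r=|U_r|$, and let $N_r$ be the number of $u\in U_r$ with $|u-o|>r-10$. Then $V_r\ge V_{r-10}+N_r$.

Suppose that $N_r\ge\gamma V_r^{(d-1)/d}$ for all $r\in[L/2,L]$. Then $V_r^{1/d}\ge V_{r-10}^{1/d}+\gamma/d$ for these $r$, so $V_L\ge(\gamma\lfloor L/20\rfloor/d)^d$. For $\eta$ small in terms of $\gamma$ and $K$, this contradicts thinness. We may thus fix $r\in[L/2,L]$ with
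\[N_r<\gamma V_r^{(d-1)/d}.\]
Let $\mathfrak B$ be the union of the blocks with $|u-o|\le r$. Let $I$ be the part of $\cK$ in the blocks of $U_r$, and let $E$ be the set of open edges from $I$ to $\mathfrak B^c$. Every open edge leaving $I$ is in $E$. As $v_i$ is connected to $\mathfrak B^c$, and $\mathfrak B$ contains neither a site of $S$ nor another $v_j$, every site of $I$ is connected within $I$ to an edge of $E$.

\smallskip\noindent\emph{Step 2: a contour of bad blocks.}
The set $\tilde U$ of indices within distance $5$ of $U_r$ is connected. Let $\Gamma$ be the set of its elements that neighbor the infinite component of its complement, and let $g=|\Gamma|$. The set $\Gamma$ is $*$-connected~\cite{Tim}. Every axis-parallel line that meets $\tilde U$ also meets $\Gamma$. So $g\ge V_r^{(d-1)/d}$ by the Loomis--Whitney inequality, and $g\ge r\ge L/2$ because $U_r$ reaches distance $r$ from $o$. In particular $N_r<\gamma g$, and $|E|\le2dK^d\gamma g$. If an edge of $E$ starts in $B_u$, then moving five steps outward from $u$ leads to $\Gamma$.

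Each element of $\Gamma$ is within distance $5$ of some $u\in U_r$ that is at distance $6$ from $\tilde U^c$. Such a $u$ has an index $u'\notin U_r$ at distance $1$. There are at least $11^{-d}g$ such $u$, and all but $N_r$ of them satisfy $|u-o|\le r-10$. For the latter, the definition of $U_r$ shows that $B_{u'}$ misses $\cK$ and that $B_u^{++}\cap\cK\subset I$. Choose among them a set $\Omega$ with pairwise distances at least $7$ and
\[|\Omega|\ge c_0g,\qquad c_0=\tfrac12\,143^{-d}.\]
The boxes $B_u^{++}$, $u\in\Omega$, are disjoint, and the open subgraph on $I$ has the following property:
\begin{equation}\label{eq:spoil}
\text{for each $u\in\Omega$, it has a path of diameter at least $K$ in $B_u^+$ and misses a block of $B_u^+$.}
\end{equation}

\smallskip\noindent\emph{Step 3: cutting.}
Make these choices for every $i$ by a fixed rule, and fix the values of the data $(r,\Gamma,\Omega,E)$ for all $i$. In this step $I,\Omega,E$ denote the unions over $i$. Let $X$ and $X^-$ be the sets of outer and inner endpoints of $E$; note that $X\subset R$. Closing $E$ is injective on the configurations with these data, and the old weight is at most $e^{\beta|E|}$ times the new one. In the new configuration,
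\[\Cl(X^-)=I\qquad\text{and}\qquad\Cl(S\cup X)=\cK\setminus I.\]
Hence $Y\subset\Cl(S\cup X)$ and $S\cup X\ncon T\cup Z$, and $\Cl(S\cup X)$ avoids $X^-$ and all $B_u^{++}$ with $u\in\Omega$.

Condition on a value $\cK'$ of $\Cl(S\cup X)$ with these properties. The edges not touching $\cK'\cup S$ then have a random-cluster law $\psi$, wired on $T$. We claim that
\begin{equation}\label{eq:peierls}
\psi\big(X^-\ncon\partial\Lambda_n,\text{ and the open cluster of $X^-$ satisfies \eqref{eq:spoil}}\big)\le\delta^{|\Omega|}.
\end{equation}
Some of the boxes may cross $\partial\Lambda_n$, so we first remove the wiring. Let $\tilde\psi$ be a random-cluster measure on $\Z^d$ with the edges touching $\cK'$ and the edges between $S$ and $\Lambda_n$ deleted. On their common edges, $\psi$ dominates $\tilde\psi$. Let $H$ be a possible value of the open cluster of $X^-$ in \eqref{eq:peierls}. The event that the cluster equals $H$ requires all edges leaving the vertex set of $H$ to be closed, which is a decreasing event. Given that, the law inside is the same free measure under $\psi$ and $\tilde\psi$. So this event is at least as likely under $\tilde\psi$ as under $\psi$. By \eqref{eq:spoil} it makes every $u\in\Omega$ bad. Summing over $H$ and applying Theorem~\ref{thm:input}(a) in the disjoint boxes $B_u^{++}$ proves \eqref{eq:peierls}.

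The configurations with the given data thus have probability at most
\[e^{\beta|E|}\delta^{|\Omega|}\;\P\big(Y\subset\Cl(S\cup X),\ S\cup X\ncon T\cup Z\big).\]
Let $w(X,X)$ be the sum of $e^{\beta|E|}\delta^{|\Omega|}$ over all data with outer endpoints $X$.

\smallskip\noindent\emph{Step 4: counting.}
For one index $i$, there are at most $L$ values of $r$ and at most $(2L+11)^dC_1^g$ sets $\Gamma$ of size $g$, where $C_1=C_1(d)$. Both $\Omega$ and the set of indices of blocks in which $E$ starts lie within distance $5$ of $\Gamma$. This leaves at most $4^{11^dg}$ choices for these two sets, and then at most $2^{2dK^d\gamma g}$ choices for $E$. Choose $\delta$ so that $C_14^{11^d}\delta^{c_0}\le e^{-3}$. Then choose $\gamma$ so that $(4e^\beta/\theta)^{2dK^d\gamma}\le e$. Since $|X|\le|E|$, for large $k$ we obtain
\[\sum_Xw(X,X)(2/\theta)^{|X|}\le\Big(L(2L+11)^d\sum_{g\ge L/2}e^{-2g}\Big)^m\le e^{-mL/2}.\]
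This proves the lemma with $c_1=1/(36K)$.
\end{proof}

\subsection{The thick case}

\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem:thick}}}]
Let $\eta_1=\theta\eta/44$, and fix $f\ge16/\eta_1$ with $5\eta_1f\ge F+1$. Take $\rho$ large enough for Proposition~\ref{prop:dens} with parameter $\eta_1/2$ and for Lemma~\ref{lem:upper} with parameter $\eta_1$. Put $\lambda=f/\rho^{d-1}$.

Fix $i$. Pack the columns of $\Lambda_n$ within distance $k/4$ of $v_i$ with disjoint $\rho$-squares, leaving out $O(\rho k^{d-2})$ columns. Let $B$ be the union of $Q(0,11k]$ over these squares $Q$, so that $|B|\le11k^d$. If $i$ is thick and $k$ is large, then $|\cK\cap B|\ge\eta k^d/2$.

The event $\cG\cap\{i\text{ is thick}\}$ is determined by the open cluster of $S\cup\{v_1,\dots,v_m\}$. Given this cluster, the law of the remaining edges is dominated by $\phi$, and $\Cl(T\cup Z)$ avoids $\cK$. Apply Lemma~\ref{lem:upper} to $A=B\setminus\cK$, noting that $Z$ is at distance at least $9k$ from $B$. With conditional probability at least $\frac12$,
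\[|\Cl(T\cup Z)\cap B|\le\theta|B|-\theta\eta k^d/2+\eta_1|B|\le(\theta-\eta_1)|B|.\]
In that case one of the squares $Q$ has $\lambda|\Cl(T\cup Z)\cap Q(0,11k]|\le11(\theta-\eta_1)fk$. Let $\pi_Q$ be the law of the subset of $Q(0,11k]$ that contains each site independently with probability $1-e^{-\lambda}$. By Markov's inequality,
\begin{align*}
\P(\cG,\ i\text{ is thick})&\le2e^{11(\theta-\eta_1)fk}\sum_Q\E\Big[e^{-\lambda|\Cl(T\cup Z)\cap Q(0,11k]|};\ Y\subset\Cl(S),\ S\ncon Z\Big]\\
&=2e^{11(\theta-\eta_1)fk}\sum_Q\sum_D\pi_Q(D)\,\P\big(Y\subset\Cl(S),\ S\cup D\ncon T\cup Z\big).
\end{align*}
Summing over $i$ defines the weights. There are at most $mk^{d-1}$ squares in total, so Proposition~\ref{prop:dens} gives
\[\sum_Dw(D,\emptyset)\P(D\ncon T)\le2mk^{d-1}e^{-11\eta_1fk/2}\le e^{-Fk}\]
for large $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tail}}
Apply Proposition~\ref{prop:dec} with $m=1$, $Y=Z=\emptyset$ and $k=\hgt(v)$. For every $v\in\Lambda_n$ at height $k\ge1$, this gives
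\begin{equation}\label{eq:arm}
\P\big(v\ncon T,\ v\text{ is connected to distance }k/4\big)\le Ce^{-ck}.
\end{equation}
The event contains $\{v\in\cC\}$, which proves the first bound. By reflection, \eqref{eq:arm} also holds at height $1-k$ with $S$ in place of $T$.

For the second bound, fix $v$ at height $k$ and take $n$ large. Except with probability $Ce^{-ck}$, the set $\cC$ misses the ball of radius $k/2$ about $v$. Given such a $\cC$, the edges in the ball dominate the free measure. By Theorem~\ref{thm:input}(c), $v$ is then connected to distance $k/4$ with probability at least $\theta-Ce^{-ck}$. With \eqref{eq:arm}, this yields
\[-\mu_n^\mp(\sigma_v)=\P(v\con T)-\P(v\con S)\ge\theta-Ce^{-ck}.\]
Let $n\to\infty$ and recall that $a(k)\le\theta$. \qed

\section{Raising the boundary beneath a peak}\label{sec:raise}

For $Y,Z\subset\Lambda_n$, let $\cE(Y,Z)=\{Y\subset\cC,\ Z\cap\cC=\emptyset\}$. The next proposition is our substitute for the maps between interfaces used at low temperature.

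\begin{proposition}\label{prop:raise}
For every $m\ge1$ and all $k$ large in terms of $m$, the following holds with $J=20k$. Let $v_1,\dots,v_m\in\Lambda_n$ have heights in $[k,10k]$ and pairwise distances greater than $k$. Let $Y,Z\subset\Lambda_n$ lie at heights $>J$, and assume that $\P_J(S\con Z)\le\theta/4$. Then
\[\P\big(\cE(Y,Z),\ v_1,\dots,v_m\in\cC\big)\le2e^{-c_1mk}\,\P_J\big(\cE(Y,Z)\big).\]
\end{proposition}

\begin{proof}
The event on the left is contained in $\cG$. Consider one term of \eqref{eq:dec}. By Lemma~\ref{lem:bhk}(b),
\begin{align*}
\P\big(Y\subset\Cl(S\cup X),\ S\cup D\ncon T\cup Z\big)&\le\P(D\ncon T)\;\P_0^{D,Z}\big(Y\subset\Cl(S\cup X)\big)\\
&\le\P(D\ncon T)\;\P_J^{D,Z}\big(Y\subset\Cl(S\cup X)\big).
\end{align*}
If $Y\subset\Cl(S\cup X)$ and $X\subset\Cl(S)$, then $Y\subset\Cl(S)$. Hence, by Lemma~\ref{lem:bhk}(a),
\[\P_J^{D,Z}\big(Y\subset\Cl(S\cup X)\big)\prod_{u\in X}\P_J^{D,Z}(u\in\cC)\le\P_J^{D,Z}(Y\subset\cC)\le\frac{\P_J(\cE(Y,Z))}{\P_J(S\cup D\ncon T\cup Z)}.\]

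Under $\P_J$, each $u\in R$ lies at depth $J+1-\hgt(u)>9k$. By the reflected form of \eqref{eq:arm}, except with probability $C|R|e^{-ck}=o(1)$, every $u\in R$ either belongs to $\cC$ or has a cluster of radius less than a quarter of its depth. Such a small cluster cannot reach $T\cup Z$, which lies above height $J$. On this event, $S\ncon Z$ therefore implies $S\cup D\ncon T\cup Z$. Consequently, for large $k$,
\[\P_J(S\cup D\ncon T\cup Z)\ge1-\theta/4-o(1)\ge\tfrac12 .\]
By \eqref{eq:lower} and Lemma~\ref{lem:profile}, we also have $\P_J^{D,Z}(u\in\cC)\ge a(9k)-\theta/4-o(1)\ge\theta/2$ for $u\in X$. So the term under consideration is at most
\[2\,(2/\theta)^{|X|}\,\P(D\ncon T)\,\P_J(\cE(Y,Z)).\]
Multiply by $w(D,X)$, sum, and use \eqref{eq:wsum}.
\end{proof}

\section{Tightness of the maximum}\label{sec:tight}

\begin{proposition}\label{prop:halve}
There is $J_0$ such that, for all $n$ and all $h>J_0$ with $\P(M_n\ge h-J_0)\le\theta/8$,
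\[\P(M_n=h)\le\tfrac12\,\P(M_n=h-J_0).\]
\end{proposition}

\subsection{Windows}
Order the sites of $\Lambda_n$ by height, breaking ties lexicographically, and let $Z_x$ be the set of sites that come after $x$. The \emph{top} of $\cC$ is its last site. Thus the top is $x$ exactly on the event $\cE(\{x\},Z_x)$.

For a large integer $k_0$, define
\[k_i=10^ik_0,\qquad J_i=20k_i,\qquad n_i=k_i^{d+1},\qquad r_0=1,\qquad r_{i+1}=3n_ir_i .\]
Note that $\log r_i=O(\log^2k_i)$. Suppose the top is $x$, with column $\hat x$. Define sets of columns $W_i$ and $\Pi_i$ by downward recursion:
\[W_i=\{y:\operatorname{dist}(y,\Pi_{i+1})\le r_{i+1}\},\qquad\Pi_i=\{\hat x\}\cup\{y\in W_i:(y,k_i)\in\cC\}.\]
The recursion is well defined because $\Pi_i=\{\hat x\}$ whenever $k_i>\hgt(x)$. Call $i\ge0$ \emph{crowded} if
\[|\cC\cap(W_i\times[k_i,k_{i+1}])|>n_i.\]
Only finitely many $i$ are crowded, and $|\Pi_i|\le n_i+1$ if $i$ is not crowded.

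\begin{lemma}\label{lem:track}
If $\hgt(x)>k_0$ and no index is crowded, then $\cC$ meets $W_0\times\{k_0\}$.
\end{lemma}

\begin{proof}
We prove the following by induction on $i$. Consider a self-avoiding path in $\cC$ with heights in $[k_0,k_{i+1}]$, which starts at height at least $k_i$ in a column of $\Pi_{i+1}$. Then it stays within horizontal distance $r_{i+1}$ of its start, and its sites at height $k_0$ lie in $W_0\times\{k_0\}$.

As long as the path is within horizontal distance $r_{i+1}$ of its start, its columns are in $W_i$. This initial portion thus has at most $n_i$ sites at heights $\ge k_i$. For $i=0$ these are all of its sites, and $n_0<r_1$ gives the claim. For $i\ge1$, each stretch of the portion below height $k_i$ leaves from a site at height $k_i$, whose column is in $\Pi_i$. By induction, the stretch moves at most $r_i$ horizontally, and its sites at height $k_0$ are in $W_0\times\{k_0\}$. The total horizontal displacement is at most $n_i(r_i+1)<r_{i+1}$, so the portion is the whole path.

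Apply this, with $k_i\le\hgt(x)\le k_{i+1}$, to an open path from $x$ to $S$ stopped at its first visit to height $k_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:halve}}
Fix $i\ge0$. The \emph{$i$-record} of a configuration consists of its top $x$ and the sets $\cC\cap(W_j\times\{k_j\})$ for $j\ge i+2$. It determines $W_j$ and $\Pi_j$ for $j\ge i+2$. Call a record \emph{admissible} if $|\Pi_j|\le n_j+1$ for all $j\ge i+2$.

The event that the $i$-record takes a given value $\xi$ is of the form $\cE(Y_\xi,Z_\xi)$. Here $Y_\xi$ consists of $x$ and the recorded sites of $\cC$, while $Z_\xi$ consists of $Z_x$ and the other sites of the windows $W_j\times\{k_j\}$, $j\ge i+2$. These events are disjoint for distinct $\xi$, under any of the measures $\P_b$.

Let $\xi$ be admissible with $\hgt(x)>J_i$. Then $Y_\xi$ and $Z_\xi$ lie above height $J_i$, and $|W_j|=e^{O(\log^2k_j)}$ for $j\ge i+2$. By Theorem~\ref{thm:tail}, if $k_0$ is large then
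\begin{equation}\label{eq:light}
\begin{aligned}
\P_{J_i}(S\con Z_\xi)&\le\P\big(M_n\ge\hgt(x)-J_i\big)+\sum_{j\ge i+2}|W_j|\,Ce^{-c(k_j-J_i)}\\
&\le\P\big(M_n\ge\hgt(x)-J_i\big)+\theta/8 .
\end{aligned}
\end{equation}
Finally, $W_i$ is contained in the set $W_\xi$ of columns within distance $2r_{i+2}$ of $\Pi_{i+2}$. This set depends only on $\xi$, and $|W_\xi|=e^{O(\log^2k_i)}$.

\smallskip\noindent\emph{No crowded index.}
In this case the $0$-record $\xi$ is admissible, and by Lemma~\ref{lem:track} some site of $W_\xi\times\{k_0\}$ belongs to $\cC$. When $\hgt(x)=h$, the hypothesis on $h$ and \eqref{eq:light} allow us to apply Proposition~\ref{prop:raise} with $m=1$ and $k=k_0$. Summing over that site and over $\xi$, we get, for large $k_0$,
\begin{equation}\label{eq:main}
\P(M_n=h,\text{ no index is crowded})\le2e^{-c_1k_0+O(\log^2k_0)}\,\P_{J_0}(M_n=h)\le\tfrac14\,\P(M_n=h-J_0).
\end{equation}

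\smallskip\noindent\emph{A crowded index.}
Suppose that $M_n=h$ and that $i$ is the largest crowded index. Use Lemma~\ref{lem:grow} to extend $\cC$ upward from its top by $J_i$ sites. The new sites are in the column $\hat x$, so no $\Pi_j$ or $W_j$ changes. The new configuration has an admissible $i$-record $\xi$ with top at height $h+J_i$. It also has more than $k_i^{d+1}$ sites of $\cC$ in $W_\xi\times[k_i,10k_i]$.

Fix $m$ with $c_1m\ge20C_0+2$. If $k_0$ is large, then $m$ of these sites have pairwise distances greater than $k_i$. There are $e^{O(m\log^2k_i)}$ possible $m$-tuples. Since $\P(M_n\ge h)\le\theta/8$, \eqref{eq:light} again allows us to apply Proposition~\ref{prop:raise}, now with $k=k_i$. Summing over the tuples and over $\xi$ gives
\begin{align*}
\P(M_n=h,\ i\text{ is the largest crowded index})&\le e^{C_0J_i}\cdot2e^{-c_1mk_i+O(m\log^2k_i)}\,\P_{J_i}(M_n=h+J_i)\\
&\le e^{-k_i}\,\P(M_n=h).
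\end{align*}
As $\sum_ie^{-k_i}\le\frac12$, adding these bounds to \eqref{eq:main} yields
\[\P(M_n=h)\le\tfrac14\P(M_n=h-J_0)+\tfrac12\P(M_n=h),\]
which proves the proposition. \qed

\subsection{Proof of Theorem~\ref{thm:max}}
Let $G(h)=\P(M_n\le h)$, and let $h_n$ be the least $h\ge0$ with $G(h)\ge1-\theta/8$.

\smallskip\noindent\emph{The order of $h_n$.}
Theorem~\ref{thm:tail} and a union bound give $h_n\le C\log n$. For the lower bound, fix $z$ with $a(z)\ge\theta/2$. Let $\mathcal A$ be the event that $(y,1-z)\in\cC$ for at least a fraction $\theta/4$ of the columns $y$. By \eqref{eq:lower}, $\P(\mathcal A)\ge\theta/4$.

On $\mathcal A\cap\{M_n\le h\}$, choose one such column, and use Lemma~\ref{lem:grow} to extend its highest site in $\cC$ up to height $h+1$. The new top identifies the column, and there are at most $h+z$ possible starting heights. Hence
\[\tfrac\theta4(2n+1)^{d-1}\,\P(\mathcal A,\ M_n\le h)\le(h+z)e^{C_0(h+z)}.\]
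Taking $h=\lfloor c\log n\rfloor$ with $c$ small gives $\P(M_n>h)\ge\theta/4-o(1)$. So $h_n\ge c\log n$ for large $n$.

\smallskip\noindent\emph{The right tail.}
Proposition~\ref{prop:halve} applies to all $h>h_n+J_0$. Summing it over $h$ and iterating,
\begin{equation}\label{eq:right}
\P(M_n>h_n+jJ_0)\le2^{-j}\theta/8\qquad(j\ge0).
\end{equation}
Conversely, $\P(M_n\ge h_n)>\theta/8$, and extending the top by Lemma~\ref{lem:grow} gives $\P(M_n\ge h_n+j)\ge e^{-C_0j}\theta/8$.

\smallskip\noindent\emph{The left tail.}
We show that $G$ is log-concave, in analogy with the log-concavity of heights for convex gradient models~\cite{She}. For $h\ge1$, let $Z$ be the set of sites at heights $\ge h+2$. By Lemma~\ref{lem:bhk}(b),
\[\frac{G(h)}{G(h+1)}=\P_0^{\emptyset,Z}(M_n\le h)\ge\P_1^{\emptyset,Z}(M_n\le h)=\frac{G(h-1)}{G(h)}.\]
Now $G(h_n-1)<1-\theta/8$, while $G(h_n+J_0)\ge1-\theta/16$ by \eqref{eq:right}. So $\log G$ increases by at least $\theta/16$ over these $J_0+1$ steps. By concavity,
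\[G(h_n-1-j)\le\exp\Big(-\frac{\theta j}{16(J_0+1)}\Big)\qquad(j\ge0).\]
Together with \eqref{eq:right}, this shows that $|\E M_n-h_n|\le C$, and all the assertions of the theorem follow. \qed

\end{document}
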